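\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\let\epsilon=\varepsilon
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\VV}{{\mathcal V}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\title[Viscosity limits for arbitrary flows]{Viscosity limits for arbitrary flows and a converse to stochastic stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dichotomy for the spectrum of $X+\epsilon\Delta$, $\epsilon\to0+$, valid for every smooth vector field $X$ on a closed manifold. Either the limit set contains an unbounded connected set, or the eigenvalues converge to resonances determined by the closed orbits and zeros of $X$. It follows that a volume preserving flow is Anosov if and only if all $C^1$-nearby volume preserving flows have discrete viscosity limits.
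\end{abstract}

\maketitle

\section{Introduction and statement of results}

Zworski \cite{Z} proposed the limit of vanishing viscosity as a general way of defining resonances. For flows, the model result is that of Dyatlov--Zworski \cite{DZ1}: if $X$ generates an Anosov flow then the eigenvalues of $X+\epsilon\Delta$ tend to the Pollicott--Ruelle resonances. Both papers assert that a discrete limit set is exceptional for other flows, and illustrate this with integrable examples. Here we determine what a discrete limit set means for an arbitrary flow, and we prove a converse to the theorem of \cite{DZ1}.

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $X$ be a real smooth vector field with flow $\varphi_t$. We put
\[ L_\epsilon:=X+\epsilon\Delta_g,\qquad \Delta_g\le0,\quad 0<\epsilon\le1. \]
(This is $-iP_\epsilon$ in the notation of \cite{DZ1}, with the flow reversed.) The eigenvalues $\lambda_j(\epsilon)$ of $L_\epsilon$ are counted with algebraic multiplicity. The {\em limit set} is
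\[ \Lambda(X):=\bigcap_{\delta>0}\ \overline{\bigcup_{0<\epsilon<\delta}\operatorname{Spec}L_\epsilon}. \]
It contains $0$, since $L_\epsilon1=0$.

A closed orbit $\gamma$, possibly iterated, has period $T_\gamma$, primitive period $T_\gamma^\#$ and linearized Poincar\'e map $P_\gamma$. We call the flow {\em nondegenerate} if $\det(I-P_\gamma)\ne0$ for every $\gamma$ and all zeros of $X$ are hyperbolic. In that case the flat trace of $\varphi_t^*$ is a positive measure on $(0,\infty)$, given by Guillemin's formula \cite{Gu}:
\begin{equation}\label{eq:mu}
\mu=\sum_\gamma\frac{T_\gamma^\#\,\delta_{T_\gamma}}{|\det(I-P_\gamma)|}+\sum_{X(p)=0}\frac{dt}{|\det(I-d\varphi_t(p))|}.
\end{equation}
We write $Z(s):=\int_{[1,\infty)}e^{-st}\,d\mu(t)$.

\begin{thm}\label{t:1}
For every $X$ and $g$ exactly one of the following holds.

{\rm(I)} $\Lambda(X)$ contains an unbounded connected set.

{\rm(II)} The flow is nondegenerate, and $Z(s)$ converges for $\Re s>0$ and continues meromorphically to $\CC$. Its poles are simple, their residues $m(\lambda)$ are positive integers, and the set of poles is $\Lambda(X)$. The eigenvalues converge with multiplicities: if $U$ is open and bounded and $\partial U\cap\Lambda(X)=\emptyset$, then for small $\epsilon$
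\[ \#\{j:\lambda_j(\epsilon)\in U\}=\sum_{\lambda\in U\cap\Lambda(X)}m(\lambda). \]
\end{thm}

Thus a discrete limit set is always a Ruelle spectrum, whether or not the flow is hyperbolic. In particular, two metrics giving discrete limit sets give the same one. Theorem \ref{t:1} also provides checkable obstructions to discreteness.

\begin{thm}\label{t:2}
In case {\rm(II)} we have $\mu([1,T])/T\to m(0)\ge1$ as $T\to\infty$. Case {\rm(I)} holds, for every metric, under each of the following conditions:

{\rm(a)} the flow is degenerate;

{\rm(b)} $X$ has no zeros and no closed orbits;

{\rm(c)} $n\ge2$ and all the multipliers of some closed orbit have modulus $1$;

{\rm(d)} there are infinitely many hyperbolic attracting closed orbits.
\end{thm}

The converse to \cite{DZ1} is the following.

\begin{thm}\label{t:3}
Let $n\ge3$ and let $X$ be divergence free for a smooth volume. Then $X$ is Anosov if and only if $\Lambda(Y)$ is discrete for all smooth divergence free $Y$ in some $C^1$ neighbourhood of $X$.

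If $X$ is any nowhere vanishing field and $\Lambda(Y)$ is discrete for all smooth $Y$ in some $C^1$ neighbourhood of $X$, then $X$ satisfies Axiom A and has no cycles.
\end{thm}

\noindent{\bf Remarks.} 1. Suppose that $X$ has no zeros and that (II) holds. Then the dynamical determinant
\[ D(s)=\exp\Big(-\sum_\gamma\frac{T^\#_\gamma e^{-sT_\gamma}}{T_\gamma|\det(I-P_\gamma)|}\Big) \]
is entire, with a zero of order $m(\lambda)$ at each $\lambda\in\Lambda(X)$. Indeed, $D'/D-Z$ is entire. For Anosov flows the continuation of $D$ is due to Giulietti--Liverani--Pollicott \cite{GLP}, see also \cite{DZ2}.

\noindent 2. The asymptotic formula in Theorem \ref{t:2} is the sum rule of Hannay--Ozorio de Almeida \cite{HO}. Here it follows from a spectral assumption alone.

\noindent 3. Theorem \ref{t:3} has to involve a neighbourhood of $X$: Example 3 below gives a non-Anosov flow of type (II). We do not have a dynamical characterization of (II) for a single flow, and our proof of Theorem \ref{t:3} does not apply to the $C^\infty$ topology. We also do not describe the connected set in (I).

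\medskip

Earlier convergence theorems for viscosity limits \cite{Dr,DZ1,GZ,KN,Xi,Z} use the structure of the problem to find a space on which the regularized operators are uniformly Fredholm. No such space is available for a general flow. Nor can quasimodes be used to locate eigenvalues, since $L_\epsilon$ is far from normal. For incompressible flows, a spectral gap of order $\epsilon$ is known to be tied to $H^1$ eigenfunctions of $X$, see Franke--Hwang--Pai--Sheu \cite{FHPS}. For numerical spectra of mixed systems see \cite{ASP}.

Our proof uses only traces. Weak noise trace formulas were derived formally by Cvitanovi\'c et al \cite{CDMV} and Gaspard \cite{Ga}. The use of a positive trace at logarithmic times is inspired by the work of Jin--Zworski \cite{JZ} on Anosov flows. If (I) fails, the number of eigenvalues in each disc stays bounded. That bounds $\tr e^{tL_\epsilon}$ for $t\ge\delta\log(1/\epsilon)$, for every $\delta>0$. When $\delta$ is small the noise has not yet spread at such times, and the trace measures the volume of the set of almost periodic points. The bound then forces nondegeneracy with exponential constants, which lets us compare the trace with $\mu$. Hadamard's theory of Hankel determinants turns this comparison into meromorphic continuation and convergence. Theorem \ref{t:3} follows by combining Theorem \ref{t:1} with the theory of star flows \cite{BR,Fe,GW}.

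We end the introduction with three examples.

\medskip\noindent{\bf Example 1.} For a volume preserving flow in dimension three, $|\det P_\gamma|=1$. Hence one non-hyperbolic closed orbit suffices for (I), by Theorem \ref{t:2}(c). This covers every flow with an elliptic closed orbit, whatever happens in the rest of phase space.

Contreras--Mazzucchelli \cite{CM} showed that, for a $C^2$ open and dense set of metrics on any closed surface, the geodesic flow is Anosov or has an elliptic closed orbit. For those metrics, therefore, $\Lambda$ is discrete {\em if and only if} the geodesic flow is Anosov. On the sphere and on the torus they are all of type (I).

\medskip\noindent{\bf Example 2.} Horocycle flows of closed hyperbolic surfaces, and all their smooth time changes, are of type (I) by (b). Suspensions of Newhouse's diffeomorphisms with infinitely many sinks \cite{Ne} are of type (I) by (d).

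\medskip\noindent{\bf Example 3.} Let $A\in SL(4,\ZZ)$ have the irreducible characteristic polynomial $z^4-z^3-z^2-z+1$. Two of its roots lie on the unit circle, one inside and one outside. Put
\[ M=(\mathbb T^4\times\RR)/\big((x,s+1)\sim(Ax,s)\big),\qquad X=\partial_s,\qquad g=ds^2+g_s, \]
where $g_s$ has constant coefficients in $x$, $\det g_s=1$ and $g_{s+1}=A^*g_s$. This flow preserves volume, and none of its closed orbits is hyperbolic.

Let $u=\sum_{m\in\ZZ^4}u_m(s)e^{2\pi im\cdot x}$ solve $L_\epsilon u=\lambda u$. Then $u_{A^tm}(s+1)=u_m(s)$. For $m\ne0$, irreducibility shows that $|(A^t)^jm|$ grows exponentially as $j\to\pm\infty$. Since $u$ is smooth, $u_m$ and its derivatives decay faster than any exponential. The function $v=e^{s/2\epsilon}u_m$ solves
\[ \epsilon v''-\big(\tfrac1{4\epsilon}+\epsilon q_m(s)\big)v=\lambda v,\qquad q_m\ge0. \]
So $u_m\not\equiv0$ implies $\lambda\le-1/4\epsilon$. The remaining eigenvalues are $2\pi ik-4\pi^2k^2\epsilon$, $k\in\ZZ$, and $\Lambda(X)=2\pi i\ZZ$.

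\medskip\noindent{\bf Notation.} The distance on $M$ is denoted by $d$. Constants $c,C>0$, and those implicit in $\OO(\bullet)$, depend on $X$ and $g$ and may change from line to line. Dependence on a parameter $\beta$ is indicated by writing $C_\beta$. For $T\ge3$ we shorten $Ce^{CT}$ to $e^{CT}$. We often use that derivatives of $\varphi_t(x)$ of a fixed order are $\OO(e^{Ct})$.

\section{Review of heat kernel bounds}\label{s:heat}

Let $U(t,s)$ be the propagator of $\partial_tu=\epsilon\Delta u+b\cdot\nabla u+au$. Here $b$ and $a$ are real and smooth and may depend on $t$ and $\epsilon$, and $|a|+|\Div b|\le C$. Then
\begin{equation}\label{eq:nash}
\begin{gathered}
\|U(t,s)\|_{L^1\to L^1}+\|U(t,s)\|_{L^\infty\to L^\infty}\le Ce^{C(t-s)},\\
\|U(t,s)\|_{L^1\to L^\infty}\le Ce^{C(t-s)}\big(\epsilon\min(t-s,1)\big)^{-n/2}.
\end{gathered}
\end{equation}
The first line is the maximum principle for the equation and for its adjoint, which has the same form. The second follows from Nash's argument \cite[Chapter 2]{Da}. The drift enters the energy estimate only through $\Div b$, so that $\partial_t\|u\|_2^2\le-2\epsilon\|\nabla u\|_2^2+C\|u\|_2^2$. Together with
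\[ \|u\|_2^{2+4/n}\le C(\|\nabla u\|_2^2+\|u\|_2^2)\|u\|_1^{4/n} \]
this gives the $L^1\to L^2$ bound, and duality gives the $L^2\to L^\infty$ bound.

Let $p_\epsilon(t,x,y)\ge0$ be the kernel of $e^{tL_\epsilon}$ with respect to the Riemannian volume. The semigroup is a contraction on $L^\infty$. Hence $\Re\lambda_j(\epsilon)\le0$, and $p_\epsilon\le C(\epsilon\min(t,1))^{-n/2}$ for all $t>0$. By Lidskii's theorem,
\begin{equation}\label{eq:theta}
\theta_\epsilon(t):=\int_Mp_\epsilon(t,x,x)\,dx=\sum_je^{t\lambda_j(\epsilon)},\qquad 0\le\theta_\epsilon(t)\le C(\epsilon\min(t,1))^{-n/2}.
\end{equation}
Weyl's inequality gives
\[ \sum_je^{t\Re\lambda_j(\epsilon)}\le\|e^{tL_\epsilon/2}\|_{\rm HS}^2\le C(\epsilon t)^{-n/2},\qquad t\le1. \]
So at most $C(R/\epsilon)^{n/2}$ eigenvalues have $\Re\lambda\ge-R$, for $R\ge1$.

It is convenient to use
\[ w_j(\epsilon):=(1-\lambda_j(\epsilon))^{-1},\qquad g_k(t):=\frac{t^{k-1}e^{-t}}{(k-1)!}, \]
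with the eigenvalues ordered so that $1\ge|w_1|\ge|w_2|\ge\cdots$. The counting bound gives $\sum_j(1-\Re\lambda_j)^{-n}\le C\epsilon^{-n/2}$. Therefore, for $k\ge n$ and $0<r\le1$,
\begin{equation}\label{eq:Sk}
\sum_jw_j(\epsilon)^k=\int_0^\infty g_k(t)\theta_\epsilon(t)\,dt,\qquad \sum_{|w_j|<r}|w_j(\epsilon)|^k\le Cr^{k-n}\epsilon^{-n/2}.
\end{equation}

\begin{lem}\label{l:top}
If {\rm(I)} fails then
\begin{equation}\label{eq:B}
\sup_{0<\epsilon\le1}\#\{j:|\lambda_j(\epsilon)|\le R\}<\infty\quad\text{for every }R.
\end{equation}
\end{lem}
\begin{proof}
All components of the closed set $\Lambda=\Lambda(X)$ are compact. In a locally compact Hausdorff space a compact component has a compact open neighbourhood. So $\Lambda\cap\{|\lambda|\le R\}$ lies in a compact set $K$ which is open in $\Lambda$. Let $U$ be the union of $\{|\lambda|<R\}$ and the $\delta$-neighbourhood of $K$, where $0<\delta<\operatorname{dist}(K,\Lambda\setminus K)$. Then $\partial U\cap\Lambda=\emptyset$.

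For small $\epsilon$ there are thus no eigenvalues on $\partial U$. By continuity in $\epsilon>0$, the number of eigenvalues in $U$ is then constant. For $\epsilon$ bounded away from $0$ we use the counting bound above. Since $R$ is arbitrary, \eqref{eq:B} follows.
\end{proof}

\begin{lem}\label{l:bd}
Assume \eqref{eq:B}. Then for every $\beta>0$,
\[ \int_{T-2}^{T+2}\theta_\epsilon(t)\,dt\le C_\beta T,\qquad T\ge3,\quad e^{-\beta T}\le\epsilon\le1. \]
\end{lem}
\begin{proof}
Take $k=\lceil T\rceil+2n$ and $r=e^{-n\beta}$ in \eqref{eq:Sk}. The terms with $|w_j|<r$ contribute at most $Ce^{-n\beta(k-n)}e^{n\beta k/2}\le C$. By \eqref{eq:B} there are at most $C_\beta$ other terms, each of modulus at most $1$. So $\int g_k\theta_\epsilon\,dt\le C_\beta$. Finally $\theta_\epsilon\ge0$, and $g_k\ge cT^{-1/2}$ on $[T-2,T+2]$ by Stirling's formula.
\end{proof}

\section{The Gaussian approximation}\label{s:gauss}

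This section does not use \eqref{eq:B}. For a positive definite matrix $\Gamma$ we write
\[ \GG(v;\Gamma):=(\det2\pi\Gamma)^{-1/2}e^{-\langle\Gamma^{-1}v,v\rangle/2}. \]
On $T_{\varphi_t(x)}M$ we consider the covariance of the linearized motion,
\[ \Gamma(t,x):=2\int_0^td\varphi_{t-s}(\varphi_sx)\,d\varphi_{t-s}(\varphi_sx)^*\,ds. \]
With $\tau:=\min(t,1)$ it satisfies $c\tau\le\Gamma\le Ce^{Ct}\tau$, and its first derivatives are $\OO(e^{Ct})$. Fix a smooth cutoff $\kappa$, equal to $1$ near $0$ and vanishing beyond half the injectivity radius. Put
\[ G_\epsilon(t,x,y):=\kappa(|v|)\,\GG(v;\epsilon\Gamma(t,x)),\qquad v=\exp_{\varphi_t(x)}^{-1}y. \]

\begin{lem}\label{l:gauss}
For $t\ge1$ and $0<\epsilon\le1$,
\[ |p_\epsilon-G_\epsilon|(t,x,y)\le Ce^{Ct}\epsilon^{(1-n)/2}\big(1+d(\varphi_tx,y)^2/\epsilon\big)^{-n}. \]
\end{lem}
\begin{proof}
Fix $x$. As a function of $(t,y)$, $p_\epsilon$ solves $\partial_tp=L_\epsilon^*p$, where $L^*_\epsilon=\epsilon\Delta-X-\Div X$. Use normal coordinates $v$ centred at $\varphi_t(x)$, with respect to a frame which is parallel along the trajectory. Let $A(t)$ be the matrix of $\nabla X$ at $\varphi_t(x)$. In these moving coordinates the equation reads
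\[
\begin{split}
\partial_tp={}&\epsilon\Delta_vp-\Div_v(A(t)v\,p)\\
&+\OO(\epsilon|v|^2)\partial_v^2p+\OO(\epsilon|v|+|v|^2)\partial_vp+\OO(|v|)p.
\end{split}
\]
Since $\dot\Gamma=A\Gamma+\Gamma A^*+2I$, the function $\GG(v;\epsilon\Gamma)$ solves the equation on the first line exactly. Terms with derivatives of $\kappa$ are supported in $|v|\ge c$, so they are bounded in the same way as the second line. We also have
\[ |\partial_v^\alpha\GG|\le C(\epsilon\tau)^{-(n+|\alpha|)/2}\exp\big(-|v|^2/(Ce^{Ct}\epsilon\tau)\big),\qquad|\alpha|\le2. \]
Hence $R:=(\partial_t-L_\epsilon^*)G_\epsilon$ satisfies
\begin{equation}\label{eq:R}
|R|\le Ce^{Ct}\epsilon^{1/2}(\epsilon\tau)^{-n/2}\exp\big(-|v|^2/(Ce^{Ct}\epsilon\tau)\big).
\end{equation}

We now conjugate by a weight, as in Davies's method \cite[Chapter 3]{Da}. Choose $\varrho\in C^\infty(M\times M)$ comparable to $d^2$, and put
\[ \omega=e^\ell:=\big(1+\varrho(\varphi_tx,y)/\epsilon\big)^n. \]
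The field $X\oplus X$ is tangent to the diagonal, so $(X\oplus X)\varrho=\OO(\varrho)$. Also $|\nabla\varrho|^2=\OO(\varrho)$. Therefore
\[ |(\partial_t+X)\ell|+\epsilon|\nabla\ell|^2+\epsilon|\Delta\ell|\le C. \]
Conjugating $\partial_t-L_\epsilon^*$ by $\omega$ gives an equation of the type considered in \S\ref{s:heat}, with
\[ b=-X-2\epsilon\nabla\ell,\qquad a=(\partial_t+X)\ell-\Div X+\epsilon|\nabla\ell|^2-\epsilon\Delta\ell. \]
Its propagator $U$ thus satisfies \eqref{eq:nash}. Both $p_\epsilon$ and $G_\epsilon$ tend to $\delta_x$ as $t\to0$, so
\[ \omega(p_\epsilon-G_\epsilon)(t)=-\int_0^tU(t,s)(\omega R)(s)\,ds. \]
By \eqref{eq:R} we have $\|\omega R(s)\|_{L^1}\le Ce^{Cs}\epsilon^{1/2}$ for all $s>0$, and $\|\omega R(s)\|_{L^\infty}\le Ce^{Cs}\epsilon^{(1-n)/2}$ for $s\ge\frac12$. We use the $L^1\to L^\infty$ bound in \eqref{eq:nash} for $s\le t-\frac12$, and the $L^\infty\to L^\infty$ bound for the remaining $s$.
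\end{proof}

\section{Nondegeneracy of closed orbits}\label{s:nondeg}

We assume \eqref{eq:B} from here to the end of the proof of Theorem \ref{t:1}. Define
\[ \VV(T,r):=\operatorname{vol}\{(t,x):|t-T|\le1,\ d(\varphi_tx,x)\le r\},\qquad T\ge3. \]
Take $\epsilon=r^2\le e^{-CT}$, with $C$ large. Lemma \ref{l:gauss} then gives $p_\epsilon(t,x,x)\ge e^{-CT}r^{-n}$ on this set. Combining this with Lemma \ref{l:bd} we obtain
\begin{equation}\label{eq:vol}
\VV(T,r)\le C_\beta e^{CT}r^n\qquad\text{for }\ e^{-\beta T}\le r^2\le e^{-CT}.
\end{equation}
It is essential that $C$ does not depend on $\beta$.

When $\varphi_t(x)$ is close to $x$, we put $F(t,x):=\varphi_t(x)-x$, using a fixed finite atlas. Then $dF=(X(\varphi_tx),\,d\varphi_t(x)-I)$ is an $n\times(n+1)$ matrix, and we write
\[ \sigma(dF):=\min_{|\xi|=1}|\xi\circ dF|. \]
The flow is nondegenerate precisely when $\sigma(dF)>0$ at all zeros of $F$ with $t>0$.

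\begin{lem}\label{l:nondeg}
The flow is nondegenerate. Moreover, there is $C_*$ such that for $T\ge3$ and $1\le t\le T$,
\begin{equation}\label{eq:ND}
d(\varphi_tx,x)\le e^{-C_*T}\ \Longrightarrow\ \sigma(dF(t,x))\ge e^{-C_*T}.
\end{equation}
\end{lem}
\begin{proof}
Put $\eta=e^{-C_1T}$. Suppose that $C_1$ is large compared with given constants $C_0$ and $C$. Then \eqref{eq:vol}, with $\beta=4C_1$, shows that
\begin{equation}\label{eq:contra}
\VV(T,e^{CT}\eta^2)\ge c\,e^{-C_0T}\eta^{2n-1}
\end{equation}
is impossible for large $T$, since the left hand side is at most $C_\beta e^{C'T}\eta^{2n}$ with $C'$ independent of $C_1$. We show that each kind of degeneracy implies \eqref{eq:contra}.

{\em Zeros.} Let $X(p)=0$ and $A=dX(p)$. For $|x-p|\le2\eta$ and $|t-T|\le1$,
\[ F(t,x)=(e^{tA}-I)(x-p)+\OO(e^{CT}\eta^2). \]
We consider points $x=p+e+y$, where $e$ lies in a subspace $E$, $|e|\le\eta$, $y\perp E$ and $|y|\le\eta^2$. If $0$ is an eigenvalue of $A$, let $E$ be an eigenline and let $|t-T|\le1$. If $\pm i\alpha\ne0$ are eigenvalues, let $E$ be a corresponding real invariant plane, let $T\in(2\pi/\alpha)\ZZ$, and let $|t-T|\le\eta$. In both cases we get a set of volume comparable to $\eta^{2n-1}$ on which $|F|\le e^{CT}\eta^2$. This is \eqref{eq:contra}. So all zeros are hyperbolic, and there are finitely many of them.

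{\em Long times.} We claim that for large $T$,
\begin{equation}\label{eq:long}
|F(T,x_0)|\le\eta^2\ \Longrightarrow\ \sigma(dF(T,x_0))\ge\eta.
\end{equation}
Suppose first that $|X(x_0)|\le e^{-C_0T}$. Then $x_0$ is within $Ce^{-C_0T}$ of a zero $p$, and
\[ d\varphi_T(x_0)=e^{TA}+\OO(e^{(C-C_0)T}),\qquad A=dX(p). \]
Hyperbolicity of $A$ implies that $(e^{TA}-I)^{-1}$ is bounded for $T\ge1$. Fixing $C_0$ large, we get \eqref{eq:long} in this case.

Now suppose that $|X(x_0)|>e^{-C_0T}$, that $|F(T,x_0)|\le\eta^2$, and that $\sigma(dF(T,x_0))<\eta$. Let $H=X(x_0)^\perp$. The restriction of $dF$ to $\RR\times H$ is a square matrix with a singular value less than $\eta$. So $|dF\,e|<\eta$ for some unit vector $e\in\RR\times H$. Let $B\subset\RR\times(x_0+H)$ be the box centred at $(T,x_0)$, of size $\eta$ along $e$ and $\eta^2$ in the other $n-1$ directions. Its $n$-dimensional volume is comparable to $\eta^{2n-1}$, and $|F|\le e^{CT}\eta^2$ on $B$ by Taylor's formula.

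We move $B$ by the flow:
\[ [0,s_0]\times B\ni(s,t,x)\longmapsto(t,\varphi_sx). \]
For a small fixed $s_0$, and $C_1>C_0$, we have $|X(\varphi_sx)-X(x_0)|\le|X(x_0)|/10$ on this set. So the map is injective and its Jacobian is at least $c|X(x_0)|$. Since $\varphi_s$ commutes with $\varphi_t$,
\[ d(\varphi_t\varphi_sx,\varphi_sx)\le Cd(\varphi_tx,x). \]
Hence the image of the map gives \eqref{eq:contra}. This proves \eqref{eq:long} for $T\ge T_0$.

{\em Short times.} Suppose that $F(t,x)=0$ and that $\xi\ne0$ annihilates $X(x)$ and $d\varphi_t(x)-I$. Then it also annihilates $d\varphi_{kt}(x)-I$ for every $k\ge1$, which contradicts \eqref{eq:long} for large $k$. So the flow is nondegenerate. For $1\le t\le T_0$, \eqref{eq:ND} follows by compactness. For $t\ge T_0$ it follows from \eqref{eq:long}, applied at time $t$.
\end{proof}

The measure $\mu$ is now defined, and we can compare it with the viscous trace. From here on, constants may depend on $C_*$.

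\begin{lem}\label{l:comp}
For $T\ge3$, $\psi\in C^1_{\rm c}((1,T))$ and $0<\epsilon\le1$,
\[ \Big|\int\psi\,\theta_\epsilon\,dt-\int\psi\,d\mu\Big|\le e^{CT}\epsilon^{1/2}\|\psi\|_{C^1}. \]
\end{lem}
\begin{proof}
Normalize $\|\psi\|_{C^1}=1$. Let $v(t,x)=\exp^{-1}_{\varphi_t(x)}x$, written in a local orthonormal frame. It is the product of $F$ and a smooth invertible matrix function of $(x,\varphi_tx)$. So \eqref{eq:ND} gives a constant $C_2$ such that $\sigma(dv)\ge e^{-C_2T}$ wherever $d(\varphi_tx,x)\le2e^{-C_2T}$.

Take a partition of unity on $[1,T]\times M$ with at most $e^{CT}$ elements. We choose the supports of diameter $e^{-C_3T}$, where $C_3$ is large, and the derivatives bounded by $e^{CT}$. It is enough to treat one element.

If $d(\varphi_tx,x)\ge e^{-C_2T}$ on its support, the element does not contribute to $\mu$. Its contribution to the trace is at most $e^{CT}\epsilon^{1/2}$, because Lemma \ref{l:gauss} gives
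\[ p_\epsilon(t,x,x)\le e^{CT}\epsilon^{-n/2}(1+d(\varphi_tx,x)^2/\epsilon)^{-n}. \]

Otherwise, let $z$ be a linear coordinate along the kernel of $dv$ at a point of the support. For $C_3$ large, the inverse function theorem shows that $(z,v)$ are coordinates near the support. The coordinate change and its inverse have $C^2$ norms at most $e^{CT}$. The error term in Lemma \ref{l:gauss} contributes at most
\[ e^{CT}\epsilon^{(1-n)/2}\int_{\RR^n}(1+|v|^2/\epsilon)^{-n}dv\le e^{CT}\epsilon^{1/2}. \]
The contribution of $G_\epsilon$ is $\iint b(z,v)\,\GG(v;\epsilon\Gamma(z,v))\,dv\,dz$, where $b$ is the product of $\psi$, the cutoffs and the Jacobian. The Lipschitz norms of $b$ and $\Gamma$ are at most $e^{CT}$, and $c\le\Gamma\le e^{CT}$. We extend $\Gamma$ to all $(z,v)$ with the same bounds. The substitution $v=\epsilon^{1/2}u$ then shows that this integral equals
\[ \int b(z,0)\,dz+\OO(e^{CT}\epsilon^{1/2}). \]
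The leading terms add up to $\iint\psi(t)\,\delta(v(t,x))\,dx\,dt$. This is the flat trace paired with $\psi$, and it equals $\int\psi\,d\mu$ by \eqref{eq:mu}.
\end{proof}

We apply Lemmas \ref{l:bd} and \ref{l:comp} with $\epsilon=e^{-\beta T}$, for one large fixed $\beta$. This gives
\begin{equation}\label{eq:mass}
\mu([T-1,T+1])\le CT,\qquad T\ge3.
\end{equation}
In particular $Z(s)$ converges for $\Re s>0$.

\section{Meromorphic continuation}\label{s:mc}

Fix $\chi\in C^\infty(\RR;[0,1])$, equal to $0$ near $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $|z|<1$ put
\begin{equation}\label{eq:f}
a_k:=\int\chi g_k\,d\mu,\qquad f(z):=\sum_{k\ge1}a_kz^{k-1}=\int\chi(t)e^{-(1-z)t}\,d\mu(t).
\end{equation}
The difference $Z(s)-f(1-s)$ is entire. The next lemma approximates $a_k$, at any prescribed exponential rate, by a power sum with boundedly many terms.

\begin{lem}\label{l:key}
For every $\rho\in(0,1)$ there are $\beta>0$ and $N$ with the following property. If $K$ is sufficiently large and $\epsilon=e^{-\beta K}$, then
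\[ \Big|a_k-\sum_{j\le N}w_j(\epsilon)^k\Big|\le\rho^k,\qquad K\le k\le2K. \]
The same estimate holds with any larger $N$.
\end{lem}
\begin{proof}
We choose parameters $\ell\ge1$, $\beta$, $r$, in this order, so that each error below is $o(\rho^k)$ as $K\to\infty$. Put
\[ \psi(t)=\chi(t)\big(1-\chi(t-\ell K)\big)g_k(t). \]
Since $0\le g_k\le1$ and $g_k'=g_{k-1}-g_k$, we have $\|\psi\|_{C^1}\le C$.

We have $g_k(t)\le2^ke^{-t/2}\le4^Ke^{-t/2}$. For $T\ge K$, Lemma \ref{l:bd} applies to our $\epsilon$. Together with \eqref{eq:mass} it gives
\[ \int_{\ell K}^\infty g_k\,(\theta_\epsilon\,dt+d\mu)\le C_\beta4^Ke^{-\ell K/3}. \]
We fix $\ell$ so that $4e^{-\ell/3}<\rho^2$. This choice does not depend on $\beta$.

Lemma \ref{l:comp} gives
\[ \Big|\int\psi\,\theta_\epsilon\,dt-\int\psi\,d\mu\Big|\le e^{C(\ell K+3)}e^{-\beta K/2}. \]
We fix $\beta$ so that $e^{C\ell-\beta/2}<\rho^2$.

By \eqref{eq:theta},
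\[ \int_0^2g_k\theta_\epsilon\,dt\le\frac{Ce^{n\beta k/2}2^k}{(k-1)!}=o(\rho^k). \]
These three estimates and \eqref{eq:Sk} show that $a_k=\sum_jw_j(\epsilon)^k+o(\rho^k)$.

Finally we fix $r$ so that $re^{n\beta/2}<\rho$. By \eqref{eq:B} there is $N$ such that $|w_j(\epsilon)|<r$ for all $j>N$ and all $\epsilon$. The second formula in \eqref{eq:Sk} then gives $\sum_{j>N}|w_j(\epsilon)|^k=o(\rho^k)$.
\end{proof}

We recall Hadamard's theorem \cite{Ha}. Suppose that $f(z)=\sum a_kz^{k-1}$ converges near $0$. Let $R_m\le\infty$ be the radius of the largest disc centred at $0$ in which $f$ is meromorphic with at most $m$ poles, counted with multiplicity. Then
\begin{equation}\label{eq:had}
l_m:=\limsup_{k\to\infty}\big|\det(a_{k+i+j})_{0\le i,j<m}\big|^{1/k}=(R_0R_1\cdots R_{m-1})^{-1}.
\end{equation}

\begin{lem}\label{l:mero}
The function $f$ in \eqref{eq:f} continues meromorphically to $\CC$.
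\end{lem}
\begin{proof}
Fix $\rho$ and $m>N$, and apply Lemma \ref{l:key} with $K=k$. For large $k$, the matrix in \eqref{eq:had} is a sum of two matrices. The first has rank at most $N$ and entries bounded by $N$. The second has entries bounded by $\rho^k$. Expanding the determinant by columns gives $l_m\le\rho^{m-N}$.

Since $\rho$ is arbitrary, $l_m^{1/m}\to0$. If all $R_m$ were at most some finite $R$, then \eqref{eq:had} would give $l_m^{1/m}\ge1/R$. So $R_m\to\infty$.
\end{proof}

\section{Proof of convergence}\label{s:conv}

\begin{proof}[Proof of Theorem \ref{t:1}]
In case (II) the limit set is discrete, so (I) and (II) exclude each other. Suppose that (I) fails. By Lemmas \ref{l:top}, \ref{l:nondeg} and \ref{l:mero}, the flow is nondegenerate and $Z$ is meromorphic in $\CC$. It remains to identify the poles.

Take any sequence $\epsilon_\nu\to0$. After passing to a subsequence, $w_j(\epsilon_\nu)\to w_j$ for every $j$. By \eqref{eq:B}, $w_j\to0$ as $j\to\infty$. We can choose arbitrarily small $0<r_1<r_2$ such that $[r_1,r_2]$ contains no $|w_j|$, and contains no $1/|z|$ with $z$ a pole of $f$. Let $J$ be the number of $j$ with $|w_j|>r_2$.

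Subtracting from $f$ its principal parts in $|z|<1/r_2$ gives
\[ a_k=e_k+\OO(r_1^k),\qquad e_k=\sum_iQ_i(k)\,\zeta_i^k,\qquad r_2<|\zeta_i|\le1. \]
The sum is finite and the $Q_i$ are polynomials. In this proof, constants may depend on $r_1$ and $r_2$ but not on $\nu$.

Apply Lemma \ref{l:key} with $\rho=r_1$, $N\ge J$ and $K_\nu=\beta^{-1}\log(1/\epsilon_\nu)$. For large $\nu$ we have $|w_j(\epsilon_\nu)|<r_1$ when $j>J$. Hence
\[ c^\nu_k:=e_k-\sum_{j\le J}w_j(\epsilon_\nu)^k=\OO(r_1^k),\qquad K_\nu\le k\le2K_\nu. \]

The sequence $k\mapsto c_k^\nu$ satisfies a linear recurrence of a fixed order $q$, whose characteristic roots have moduli in $[r_2,1]$. The companion matrix of the backward recurrence is therefore bounded uniformly in $\nu$, and has spectral radius at most $1/r_2$. By Schur triangularization, its $i$th power has norm $\OO(i^qr_2^{-i})$. We run the recurrence backwards from $q$ consecutive indices near $K_\nu$. For each fixed $k\ge1$ this gives
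\[ |c_k^\nu|\le CK_\nu^q(r_1/r_2)^{K_\nu}\longrightarrow0. \]

Thus $e_k=\sum_{j\le J}w_j^k$ for all $k\ge1$. This means that $f(z)-\sum_{j\le J}w_j/(1-w_jz)$ is holomorphic in $|z|<1/r_2$. With $z=1-s$ and $\lambda_j:=1-1/w_j$ we have
\[ \frac{w_j}{1-w_jz}=\frac1{s-\lambda_j}. \]
Letting $r_2\to0$, we see that the poles of $Z$ are simple and are exactly the $\lambda_j$ with $w_j\ne0$. The residue at $\lambda$ is $\#\{j:\lambda_j=\lambda\}$.

So the limits, with their multiplicities, do not depend on the subsequence. This proves (II).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
In case (II), $0\in\Lambda(X)$ is a pole of $Z$, so $sZ(s)\to m(0)\ge1$ as $s\to0+$. Karamata's Tauberian theorem gives $\mu([1,T])\sim m(0)T$.

Condition (a) contradicts (II) directly, and (b) would give $\mu=0$.

In (c) we may assume that the flow is nondegenerate. Then there is a pair of multipliers $e^{\pm i\alpha}$ with $\alpha/2\pi$ irrational. By Dirichlet's theorem, for every $K$ there is $k\le K$ with $|1-e^{ik\alpha}|\le2\pi/K$, and $k\to\infty$ as $K\to\infty$. The $k$th iterate of the orbit has weight at least $cK^2$ in \eqref{eq:mu}. So $\mu([1,T])/T$ is unbounded, which excludes (II).

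For a hyperbolic attracting orbit, $\det(I-P_\gamma^k)\to1$. Its iterates therefore contribute $T+o(T)$ to $\mu([1,T])$. In case (II) there are thus at most $m(0)$ such orbits, which excludes (d).
\end{proof}

\section{Stable discreteness and hyperbolicity}\label{s:anosov}

A vector field is called a {\em star} field if all $C^1$ fields in some $C^1$ neighbourhood of it have only hyperbolic zeros and closed orbits. In the divergence free class one allows only divergence free perturbations. We use two known results, valid for $n\ge3$.

\begin{itemize}
\item A star field of the divergence free class has no zeros and is Anosov. This is due to Bessa--Rocha \cite{BR} for $n=3$ and to Ferreira \cite[Theorem 1]{Fe} for $n\ge4$.
\item A nowhere vanishing star field satisfies Axiom A and has no cycles. This is due to Gan--Wen \cite{GW}.
\end{itemize}

These results concern $C^1$ fields, while Theorem \ref{t:1} requires smooth ones. The following version of Franks's lemma \cite{Fr} passes from one class to the other.

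\begin{lem}\label{l:franks}
Let $n\ge3$, and let $Y$ be a $C^1$ field with a non-hyperbolic zero or closed orbit. Then $Y$ is a $C^1$ limit of smooth fields with degenerate flows. If $Y$ is divergence free, these fields can be taken divergence free.
\end{lem}
\begin{proof}
We treat the divergence free case. The other case follows by dropping the conditions on traces and determinants, and using $W=\kappa(|y|/\delta)B(t)y\cdot\partial_y$ in the last step.

By Zuppa's theorem \cite{Zu} there are smooth divergence free fields $Y_k\to Y$ in $C^1$. Suppose first that $Y$ has a non-hyperbolic zero $p$. We add to $Y_k$ a smooth divergence free field whose $1$-jet at $p$ is that of $Y-Y_k$. It can be chosen to depend linearly on that jet, so it tends to $0$. This settles the case of a zero.

Now let $\gamma$ be a non-hyperbolic closed orbit through $p$, and fix a transversal at $p$. We first close the orbit of $p$ for $Y_k$. Consider the first variation of the return point of $p$ when $Y$ is perturbed by a smooth divergence free field $W$. This linear function of $W$ is onto. Otherwise there would be a continuous nonvanishing covector field $\xi$ along $\gamma$ such that
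\[ \int\langle\xi(t),W(\gamma(t))\rangle\,dt=0 \]
for all such $W$ supported in a small ball centred on $\gamma$. In that ball the measure $\xi\delta_\gamma$ would then be the differential of a function of bounded variation. That function would be constant on the connected complement of $\gamma$, forcing $\xi=0$.

Choose $W_1,\dots,W_{n-1}$ whose variations form a basis. The return point of $p$ for $Y_k+\sum a_iW_i$, as a function of small $a$, converges uniformly to a local diffeomorphism taking $0$ to $p$. By a degree argument it equals $p$ for some $a=a(k)\to0$. So we may assume that $Y_k$ has a closed orbit $\gamma_k$ through $p$. The linearized Poincar\'e maps satisfy $P_k\to P$ and $\det P_k=\det P=\pm1$.

Since $P$ has an eigenvalue of modulus one, there is $P'$ arbitrarily close to $P$, with the same determinant, having a root of unity as an eigenvalue. For large $k$, the matrix $Q=P_k^{-1}P'$ is close to $I$ and $\tr\log Q=0$.

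Along an arc of $\gamma_k$ of fixed duration take coordinates $(t,y)$ in which $\gamma_k(t)=(t,0)$ and the volume is $dt\,dy$. We can choose them so that their differentials along $\gamma_k$, and the inverses of these, are bounded uniformly in $k$. Let $\Phi(t)$ be the linearized transversal flow, starting at $p$. Put
\[ B(t)=h(t)\Phi(t)(\log Q)\Phi(t)^{-1}, \]
where $h$ is a fixed smooth function supported inside the arc with $\int h=1$. Then $\tr B=0$. Define
\[ W=\frac1{n-1}\sum_{i,j}\partial_{y_j}\Big(\kappa(|y|/\delta)\big(y_j(By)_i-y_i(By)_j\big)\Big)\partial_{y_i}. \]
This field is smooth and divergence free, and it equals $B(t)y\cdot\partial_y$ near $y=0$. For $\delta$ small, depending on $k$, we have $\|W\|_{C^1}\le C|\log Q|$. The field $Y_k+W$ has the closed orbit $\gamma_k$, with linearized Poincar\'e map $P_kQ=P'$. Some iterate of that orbit is degenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
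The Anosov condition is $C^1$ open, and smooth Anosov fields have discrete limit sets by \cite[Theorem 1]{DZ1}. This gives one implication.

Conversely, suppose that $\Lambda(Y)$ is discrete for all smooth $Y$ of the relevant class in an open $C^1$ neighbourhood of $X$. By Theorem \ref{t:1}, all these fields have nondegenerate flows. By Lemma \ref{l:franks}, no $C^1$ field of the class in that neighbourhood has a non-hyperbolic zero or closed orbit. So $X$ is a star field, and the two results quoted above complete the proof.
\end{proof}

\end{document}
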